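\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TV}{{\mathrm{TV}}}
\newcommand{\op}{{\mathrm{op}}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\He}{He}
\DeclareMathOperator{\erf}{erf}
\DeclareMathOperator{\law}{law}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}

\title[The cut-off profile of the uniform plane Kac walk]{The cut-off profile of the uniform plane Kac walk and of conjugation invariant walks on $SO(N)$}
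\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 60J05, 60B15, 22E46, 43A75}
\keywords{Random walk on a group, cut-off profile, character bounds, integration by parts}

\begin{document}

\begin{abstract}
Hough and Jiang proved a total variation cut-off for the uniform plane Kac walk on $SO(2n+1)$. We find the distance to Haar measure at every time, on every $SO(N)$, up to an error $O(N^{-\kappa})$ that is uniform in the law of the angle. The cut-off profile is $\erf(e^{-c}/\sqrt 8)$. The same formula holds for the walk generated by an arbitrary conjugacy class, after a bounded number of steps. On $SO(N)$ this refines the recent cut-off theorem of Avni, Glazer, Keevash and Lifshitz. For random conjugacy classes we reduce the distance to that of an explicit mixture of Gaussians on the line, and we deduce the profile of Brownian motion on $SO(N)$. The proofs rest on a new bound for character ratios, obtained by integrating by parts on a conjugacy class once for each column of the Young diagram.
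\end{abstract}

\maketitle

\section{Introduction}

When a family of Markov chains has a cut-off, one would like to know the shape of the transition, which is called its \emph{profile}. Many profiles are known on finite groups, but few on continuous ones. A basic continuous example is Kac's walk on $SO(N)$, which repeatedly rotates in a randomly chosen coordinate plane; see \cite{PS, Liu, Jiang} for recent work on the order of its mixing time. Much finer questions can be asked when the plane is chosen uniformly among all $2$-planes of $\R^N$, since the walk is then invariant under conjugation.

Write $\nu$ for the Haar probability measure on $SO(N)$. For $g\in SO(N)$ let $\mu_g$ be the law of $U^{-1}gU$ with $U\sim\nu$. Let $R_\theta$ be the rotation by $\theta$ in the first coordinate plane. Given a Borel probability measure $\xi$ on $[0,\pi]$, the \emph{uniform plane Kac walk} starts at the identity and has step distribution
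\[
 \mu_\xi=\int \mu_{R_\theta}\,d\xi(\theta).
\]
We put $\xi(\sigma^2)=\int\sin^2\frac\theta2\,d\xi(\theta)$. Total variation is normalized by $\|\mu-\nu\|_\TV=\sup_B(\nu(B)-\mu(B))$. Let $Z$ be a standard Gaussian variable, $\gamma$ its law, and
\[
 \Psi(m)=\|\law(m+Z)-\gamma\|_\TV=\erf\left(\frac{|m|}{\sqrt8}\right).
\]
Throughout, $\kappa>0$ is a small absolute constant, and implied constants are absolute unless a subscript says otherwise.

\begin{theorem}\label{thm:kac}
For every $N\ge3$, every probability measure $\xi$ on $[0,\pi]$ and every integer $t\ge0$,
\[
 \left\|\mu_\xi^{*t}-\nu\right\|_\TV=\Psi\left(N\left(1-\frac{4\xi(\sigma^2)}{N}\right)^t\right)+O(N^{-\kappa}).
\]
In particular, if $\xi=\xi_N\neq\delta_0$ is arbitrary, $c\in\R$ is fixed and $t=\left\lfloor\frac{N(\log N+c)}{4\xi(\sigma^2)}\right\rfloor$, then
\[
 \lim_{N\to\infty}\left\|\mu_\xi^{*t}-\nu\right\|_\TV=\erf\left(\frac{e^{-c}}{\sqrt8}\right).
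\]
\end{theorem}

Rosenthal \cite{Ros} introduced the walk with a fixed angle, proved the lower bound on its mixing time, and proved cut-off for $\theta=\pi$. Porod \cite{Por} treated random reflections. The main theorem of Hough and Jiang \cite[Theorem 1.1]{HJ} states that, for odd $N$ and fixed $\xi$, the distance at the time above tends to $1$ as $c\to-\infty$ and to $0$ as $c\to\infty$. Theorem \ref{thm:kac} gives the value of the distance for each $c$. It also covers both parities of $N$ and lets $\xi$ vary freely with $N$.

Our argument does not use that the steps are plane rotations. Set
\[
 r(g)=\frac{\tr g}{N},\qquad \delta=\frac1{15000}.
\]
We have not tried to optimize $\delta$.

\begin{theorem}\label{thm:class}
For every $N\geq 3$, every $g\in SO(N)$ and every integer $t\ge1/\delta$, with $m=Nr(g)^t$,
\[
 \left\|\mu_g^{*t}-\nu\right\|_\TV=\Psi(m)+O(N^{-\kappa}).
\]
If moreover $|m|\le A$ and $N$ is sufficiently large in terms of $A$, then $\mu_g^{*t}$ has a density $F$, and
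\[
 \|F-1\|_{L^2(\nu)}^2=e^{m^2}-1+O_A(N^{-1/2}).
\]
\end{theorem}

The strongest earlier result on general conjugacy classes is due to Avni, Glazer, Keevash and Lifshitz \cite[Theorem 1.4]{AGKL}. Put $T=\log N/\log(N/\max(1,|\tr g|))$. They show that if $T\to\infty$, then the walk is far from $\nu$ at time $(1-\epsilon)T$ and close to it, even in $L^2$, at time $(1+\epsilon)T$, for each fixed $\epsilon>0$. They also find the mixing time when $T$ tends to a large non-integer limit. On $SO(N)$, Theorem \ref{thm:class} contains both statements, and it adds the window, the profile and an error term. Their work also covers the unitary and symplectic groups, which we do not consider. Theorem \ref{thm:class} is an orthogonal counterpart of Teyssier's Poissonian profile for conjugacy classes of the symmetric group with a positive proportion of fixed points \cite{Tey26}.

The total variation statements above are cases of the following theorem, in which the conjugacy class may be random and may change from step to step.

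\begin{theorem}\label{thm:general}
Let $g_1,\dots,g_t$ be independent random elements of $SO(N)$, each with a conjugation invariant law. Let $Z$ be independent of them, and set
\[
 M=N\prod_{i=1}^t r(g_i),\qquad M_*=N\prod_{i=1}^t\max\left(|r(g_i)|,N^{-\delta}\right).
\]
Then
\[
 \Big|\,\|\law(g_1\cdots g_t)-\nu\|_\TV-\|\law(M+Z)-\gamma\|_\TV\Big|\le\PP\big(M_*>\max(|M|,1)\big)+O(N^{-\kappa}).
\]
The probability on the right vanishes if $|\tr g_i|\ge N^{1-\delta}$ almost surely for each $i$.
\end{theorem}

\begin{remark}
The randomness of $M$ can change both the window and the profile. Take steps of law $\frac12(\delta_I+\mu_g)$ with $r(g)=\frac12$, and put $L=\log_2N$. Then $L-\log_2M$ is binomial with parameters $t$ and $\frac12$. By Theorem \ref{thm:general} and the central limit theorem, the distance at time $\lfloor 2L+c\sqrt{2L}\rfloor$ tends to $\PP(Z>c)$.
\end{remark}

We give two further consequences. The first concerns walks generated by conjugates of elements of $SO(k)$, whose analysis is posed as a problem in \cite{HJ}.

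\begin{corollary}\label{cor:rank}
Let $2\le k\le N/4$, and let $\mu$ be a conjugation invariant probability measure supported on conjugates of elements of $SO(k)\subset SO(N)$. With $\bar r=\int r\,d\mu$, for all $t\ge0$,
\[
 \|\mu^{*t}-\nu\|_\TV=\Psi(N\bar r^{\,t})+O\left(N^{-\kappa}+\left(\frac{k\log N}{N}\right)^{1/4}\right).
\]
\end{corollary}

M\'eliot \cite{Mel} proved cut-off for Brownian motion on the classical compact groups and symmetric spaces, and Teyssier \cite{Tey25} asked for the profiles. We obtain the answer for $SO(N)$.

\begin{corollary}\label{cor:BM}
Let $B_s$ be Brownian motion on $SO(N)$, started at the identity and normalized by $\E\tr B_s=Ne^{-s/2}$. For all $s\ge0$,
\[
 \|\law(B_s)-\nu\|_\TV=\Psi(Ne^{-s/2})+O(N^{-\kappa}).
\]
\end{corollary}

The principal new ingredient is a character bound. Let $\lambda$ be the Young diagram of an irreducible representation, let $\lambda'_j$ be the height of its $j$th column, and let $r_\lambda(g)=\chi_\lambda(g)/d_\lambda$ be the character ratio. Define
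\begin{equation}\label{eq:uw}
 u_j=\frac{\max(j,\lambda'_j)}{N},\qquad w(u)=22u+4\sqrt u.
\end{equation}

\begin{theorem}\label{thm:char}
For $N\ge24$, every irreducible representation of $SO(N)$ and every $g\in SO(N)$,
\[
 |r_\lambda(g)|\le\prod_{j=1}^{\lambda_1}\left(\frac{r(g)^2+w(u_j)}{1+w(u_j)}\right)^{\lambda'_j/2}.
\]
\end{theorem}

The bounds of \cite[Theorem 1.3]{AGKL} compare $|r_\lambda(g)|$ with a power of $d_\lambda$, with a factor $1+o(1)$ in the exponent. Inside the cut-off window that factor permits a loss of $N^{o(1)}$ for each box of $\lambda$, which is too much for a profile. Theorem \ref{thm:char} avoids this loss. Its proof is the same for all $\lambda$ and all $g$, whereas the arguments of \cite{HJ} and \cite{AGKL} divide into several regimes. We write $r_\lambda(g)$ as an average of a product of minors, dominate the product by a Gibbs weight, and estimate the partition function one column at a time.

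Several other ingredients are borrowed. The use of characters goes back to Diaconis and Shahshahani \cite{DS}. Finding a profile by discarding the high frequencies and resumming the low ones with orthogonal polynomials is the method of Teyssier \cite{Tey20}; see also \cite{NOT, FTW}. Conditioning on the conjugacy classes of the steps before passing to $L^2$ is taken from \cite{HJ}. Highest weight matrix coefficients and integration by parts against a Gibbs weight are classical tools.

\subsection*{List of Notations}
\begin{itemize}
\item $n=\lfloor N/2\rfloor$ is the rank of $SO(N)$, and $K=\lfloor\log N\rfloor$.
\item $|\lambda|$ is the number of boxes of $\lambda$, and $f^\lambda$ is its number of standard tableaux.
\item $\He_k$ is the monic Hermite polynomial of degree $k$ for the measure $\gamma$.
\item For a matrix $X$, $\|X\|$ is the Hilbert--Schmidt norm, $\|X\|_\op$ is the operator norm, and $\bar X$ is the entrywise conjugate.
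\item $\sum_A$ runs over the basis $A=e_ae_b^T-e_be_a^T$, $a<b$, of $\mathfrak{so}(N)$.
\item $x\ll y$ means $x=O(y)$.
\end{itemize}
The total variation statements are trivial for bounded $N$. Outside Section \ref{sec:char} we therefore assume that $N$ exceeds a sufficiently large absolute constant.

\section{Background on representation theory}

A reference for this section is \cite{FH}. The irreducible representations of $SO(N)$ have integer highest weights $\lambda_1\ge\dots\ge\lambda_n\ge0$ when $N$ is odd, and $\lambda_1\ge\dots\ge\lambda_{n-1}\ge|\lambda_n|$ when $N$ is even. In the even case, changing the sign of $\lambda_n$ amounts to conjugating the argument by a reflection. This preserves $d_\lambda$ and $r(g)$, so in proving our bounds we may take $\lambda_n\ge0$. We attach to each representation the diagram $(\lambda_1,\dots,\lambda_{n-1},|\lambda_n|)$. A diagram belongs to at most two representations. If $|\lambda|<n$ it belongs to exactly one, and the character is real.

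The Fourier coefficients of $\mu_{g_1}*\dots*\mu_{g_t}$ are
\begin{equation}\label{eq:a}
 a_\lambda=\int\chi_\lambda\,d(\mu_{g_1}*\dots*\mu_{g_t})=d_\lambda\prod_{i=1}^tr_\lambda(g_i).
\end{equation}
If $\sum|a_\lambda|^2<\infty$, the measure has the $L^2$ density $\sum a_\lambda\overline{\chi_\lambda}$.

For $|\lambda|=k<n$, the formula of El Samra and King \cite{EK} expresses $d_\lambda$ as $f^\lambda/k!$ times a product of $k$ factors, each within $2k$ of $N$. Hence
\begin{equation}\label{eq:smalldim}
 d_\lambda=\frac{f^\lambda}{k!}N^k\left(1+O\left(\frac{k^2}N\right)\right),\qquad k\le K.
\end{equation}
We also recall that $\sum_{|\lambda|=k}(f^\lambda)^2=k!$.

\begin{lemma}\label{lem:hermite}
For $k\le K$ we have $\sum_{|\lambda|=k}f^\lambda\chi_\lambda=\He_k(\tr)$.
\end{lemma}

\begin{proof}
Call the left side $S_k$. For $|\lambda|\le n-2$, the product $\tr\cdot\chi_\lambda$ is the sum of the characters whose diagrams arise from $\lambda$ by adding or removing one box. For any diagram $\eta$, the sum of $f^\lambda$ over the diagrams obtained by removing a box from $\eta$ is $f^\eta$. The sum over those obtained by adding a box is $(|\eta|+1)f^\eta$. Thus $\tr\cdot S_k=S_{k+1}+kS_{k-1}$, which is the Hermite recurrence.
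\end{proof}

We next give an integral formula for the character ratio. Let $v_a=(e_{2a-1}+ie_{2a})/\sqrt2$ for $a\le n$. Let $P_k$ be the orthogonal projection of $\C^N$ onto $\mathcal V_k=\mathrm{span}(v_1,\dots,v_k)$. These spaces are isotropic, so that
\begin{equation}\label{eq:iso}
 P_k^T=\bar P_k,\qquad P_k\bar P_l=\bar P_lP_k=0\qquad(1\le k,l\le n).
\end{equation}
For a matrix $h$ we write $h_k$ for $P_khP_k$, regarded as an operator on $\mathcal V_k$.

\begin{lemma}\label{lem:minors}
Let $\lambda_n\ge0$ and let $h\sim\mu_g$. Then
\[
 r_\lambda(g)=\E\prod_{j=1}^{\lambda_1}\det h_{\lambda'_j}.
\]
\end{lemma}

\begin{proof}
The unit vector $\mathbf v_\lambda=\bigotimes_j(v_1\wedge\dots\wedge v_{\lambda'_j})$ in $\bigotimes_j\Lambda^{\lambda'_j}\C^N$ is a highest weight vector of weight $\lambda$. It therefore generates a copy of the irreducible representation $\pi_\lambda$. The product of minors equals $\langle\pi_\lambda(h)\mathbf v_\lambda,\mathbf v_\lambda\rangle$, and $\E\pi_\lambda(h)=r_\lambda(g)I$ by Schur's lemma.
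\end{proof}

Comparison of entries gives, for complex matrices $X$ and $Y$,
\begin{equation}\label{eq:casimir}
 \sum_AAXA=X^T-(\tr X)I,\qquad\sum_A\tr(AX)\tr(AY)=\tr\left((X^T-X)Y\right).
\end{equation}
In particular $\sum_AA^2=-(N-1)I$. Finally, we need the following known form of the central limit theorem for the trace.

\begin{lemma}\label{lem:clt}
If $X\sim\nu$, then $\|\law(\tr X)-\gamma\|_\TV\ll1/N$.
\end{lemma}

\begin{proof}
Meckes \cite{Mec} proved the following. If $\varphi$ is a Laplace eigenfunction on a compact Riemannian manifold, with eigenvalue $-e<0$ and $\E\varphi^2=1$ for the normalized volume, then
\[
 \|\law(\varphi)-\gamma\|_\TV\le\frac2e\,\E\big||\nabla\varphi|^2-\E|\nabla\varphi|^2\big|.
\]
Take the metric in which the matrices $A$ are orthonormal, and $\varphi=\tr$. By \eqref{eq:casimir}, $e=N-1$ and $|\nabla\varphi|^2=N-\tr X^2$. The function $\tr X^2=1+\chi_{(2)}-\chi_{(1,1)}$ has variance $2$.
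\end{proof}

\section{Deterministic conjugacy classes}\label{sec:det}

In this section $g_1,\dots,g_t$ are fixed, and $a_\lambda$ is given by \eqref{eq:a}. Set
\[
 \ell(g)=\min\left(\log\frac1{|r(g)|},\,\delta\log N\right),\qquad\Lambda=\sum_{i=1}^t\ell(g_i),
\]
and
\[
 m=N\prod_{i=1}^tr(g_i),\qquad m_*=Ne^{-\Lambda},\qquad D=\max(m_*,1).
\]
Note that $|m|\le m_*\le D$. Put $C_0=4\cdot10^6$. We prove one estimate for the small representations and one for all the rest.

\begin{proposition}\label{prop:small}
For $|\lambda|=k\le K$,
\[
 a_\lambda=\frac{f^\lambda}{k!}\left(m^k+O\left(D^kN^{-1/2}\right)\right).
\]
\end{proposition}

\begin{proposition}\label{prop:large}
If $D\le\sqrt N$, then
\[
 \sum_{|\lambda|>K}|a_\lambda|^2\le e^{2C_0D^2-K}.
\]
\end{proposition}

Before proving these we draw the conclusions that we need. Let
\[
 H_m(x)=\sum_{k=0}^K\frac{m^k}{k!}\He_k(x).
\]
This is a truncation of the Hermite expansion of $e^{mx-m^2/2}$, the density of $m+Z$ with respect to $\gamma$. The functions $\He_k/\sqrt{k!}$ are orthonormal in $L^2(\gamma)$. For $k\le K$, Lemma \ref{lem:hermite} shows that their compositions with $\tr$ are orthonormal in $L^2(\nu)$. Hence
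\begin{equation}\label{eq:Hnorm}
 \|H_m(\tr)\|_{L^2(\nu)}^2=\|H_m\|_{L^2(\gamma)}^2\le e^{m^2},
\end{equation}
and
\begin{equation}\label{eq:Htail}
 \big\|H_m-e^{mx-m^2/2}\big\|_{L^2(\gamma)}^2=\sum_{k>K}\frac{m^{2k}}{k!}\le e^{em^2-K}\ll\frac{e^{3m^2}}N.
\end{equation}

\begin{proposition}\label{prop:density}
If $D\le\sqrt N$, then $\mu_{g_1}*\dots*\mu_{g_t}$ has a density $F$, and
\[
 \|F-H_m(\tr)\|_{L^2(\nu)}\ll e^{C_0D^2}N^{-1/2}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:hermite}, Plancherel's identity and the two propositions, the square of the norm is
\[
 \sum_{k\le K}\sum_{|\lambda|=k}\left|a_\lambda-\frac{f^\lambda m^k}{k!}\right|^2+\sum_{|\lambda|>K}|a_\lambda|^2\ll\frac1N\sum_{k\geq 0}\frac{D^{2k}}{k!}+\frac{e^{2C_0D^2}}{N}.\qedhere
\]
\end{proof}

\begin{proof}[Deduction of the $L^2$ statement in Theorem \ref{thm:class}]
Take all $g_i=g$. If $|r(g)|\ge N^{-\delta}$ then $m_*=|m|$. Otherwise $m_*=N^{1-\delta t}\le1$. In both cases $D\le\max(A,1)$. Now apply Proposition \ref{prop:density} and
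\[
 \|H_m(\tr)-1\|^2_{L^2(\nu)}=\sum_{k=1}^K\frac{m^{2k}}{k!}=e^{m^2}-1+O_A(1/N).\qedhere
\]
\end{proof}

We use Proposition \ref{prop:density} up to the threshold
\[
 D_0=\left(\frac{\log N}{4C_0}\right)^{1/2},
\]
where its error term is $N^{-1/4}$. Beyond the threshold, the trace separates the walk from Haar measure.

\begin{lemma}\label{lem:far}
Suppose that $m_*=|m|>D_0$, and let $X\sim\mu_{g_1}*\dots*\mu_{g_t}$. Then
\[
 \PP(|\tr X|<D_0/2)\ll N^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Here $D=|m|$. For $k\le K$, Lemma \ref{lem:hermite} and Proposition \ref{prop:small} give
\[
 \E\He_k(\tr X)=\sum_{|\lambda|=k}f^\lambda a_\lambda=m^k+O\left(|m|^kN^{-1/2}\right),
\]
while $\E\He_k(m+Z)=m^k$. Let $q=\lfloor D_0^2/200\rfloor$. Then $2q\le K$ and $(\E Z^{2q})^{1/2q}\le\sqrt{2q}\le|m|/10$. From the Hermite expansion
\[
 (x-m)^{2q}=\sum_{k=0}^{2q}\binom{2q}k\E\left[(Z-m)^{2q-k}\right]\He_k(x)
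\]
we obtain
\begin{align*}
 \E(\tr X-m)^{2q}&=\E Z^{2q}+O\left(N^{-1/2}\,\E(|Z|+2|m|)^{2q}\right)\\
 &\ll(|m|/10)^{2q}+N^{-1/2}(2.1|m|)^{2q}.
\end{align*}
By Markov's inequality, $\PP(|\tr X-m|>|m|/2)\ll5^{-2q}+N^{-1/2}5^{2q}$. This suffices, since $q\gg\log N$ and $5^{2q}\le N^{1/4}$.
\end{proof}

\subsection{Character ratios of small representations}

The next estimate is proportional to $\ell(g)$. This allows us to multiply it over arbitrarily many steps, however small they are.

\begin{lemma}\label{lem:small}
For $|\lambda|=k\le K$ and every $g\in SO(N)$,
\[
 \left|r_\lambda(g)-r(g)^k\right|\le N^{-3/4}\,\ell(g)\,e^{-k\ell(g)}.
\]
\end{lemma}

\begin{proof}
We may assume $k\ge1$. Write $r=r(g)$ and $\ell=\ell(g)$, and let $h\sim\mu_g$, so that $\E h=rI$. We first show that for $q\ge2$ and all $a,b$,
\begin{equation}\label{eq:entry}
 \E\left|(h-rI)_{ab}\right|^q\le(1-r^2)\left(\frac{2q}{\sqrt N}\right)^q.
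\end{equation}

A diagonal entry has the law of $x^TYx$, where $x$ is uniform on the unit sphere and $Y=g-rI$. Here $\tr Y=0$ and $\|Y\|^2=N(1-r^2)$. Write $x=\zeta/|\zeta|$ with $\zeta$ a standard Gaussian vector. Then $\zeta^TY\zeta$ lies in the second Wiener chaos and has variance at most $2\|Y\|^2$. By hypercontractivity \cite[Theorem 5.10]{Jan}, its $L^q$ norm is at most $q-1$ times its $L^2$ norm. Since $|\zeta|^2$ is independent of $x$ and has $L^q$ norm at least $N$, the $L^q$ norm of $x^TYx$ is at most $q\sqrt{2(1-r^2)/N}$. This proves \eqref{eq:entry} for $a=b$.

An off-diagonal entry is $h_{ab}=x^Tgy$, where $x,y$ is a uniform orthonormal pair. Given $y$, it has the law of $(1-h_{bb}^2)^{1/2}$ times a coordinate of a uniform unit vector in $\R^{N-1}$. Such a coordinate has $L^q$ norm at most $\sqrt{q/(N-1)}$. Also $\E(1-h_{bb}^2)^{q/2}\le1-\E h_{bb}^2\le1-r^2$. This proves \eqref{eq:entry} for $a\ne b$.

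Now put $W=h_k-rI$, an operator on $\mathcal V_k$ with mean zero. It is a compression of the upper left $2k\times2k$ corner of $h-rI$. By \eqref{eq:entry} and Minkowski's inequality,
\[
 \E\|W\|_\op^q\le(1-r^2)\left(\frac{8k^2q}{\sqrt N}\right)^q.
\]
We may regard $\mathbf v_\lambda$ as a unit vector in $\mathcal V_k^{\otimes k}$, and then Lemma \ref{lem:minors} reads
\[
 r_\lambda(g)=\E\langle(rI+W)^{\otimes k}\mathbf v_\lambda,\mathbf v_\lambda\rangle.
\]
Expand the tensor power. The terms linear in $W$ have mean zero. Since $|r|\le e^{-\ell}$ and $e^\ell\le N^\delta$,
\[
 |r_\lambda(g)-r^k|\le\sum_{q=2}^k\binom kq|r|^{k-q}\,\E\|W\|^q_\op\le(1-r^2)e^{-k\ell}\sum_{q\ge2}\left(8k^4N^{\delta-1/2}\right)^q.
\]
The last sum is at most $\frac12N^{-3/4}$, and $1-r^2\le2\ell$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
The case $k=0$ is trivial. For $k\ge1$ put $\epsilon=N^{-3/4}$. Lemma \ref{lem:small} and $|r(g_i)|\le e^{-\ell(g_i)}$ give
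\[
 \left|N^k\prod_ir_\lambda(g_i)-m^k\right|\le N^ke^{-k\Lambda}\left(\prod_i(1+\epsilon\ell(g_i))-1\right)\le m_*^k\left(e^{\epsilon\Lambda}-1\right).
\]
If $\Lambda\le2\log N$, the right side is $O(D^k\epsilon\log N)$. If $\Lambda>2\log N$, then $m_*<1$ and the right side is at most $Ne^{-(1-\epsilon)\Lambda}\ll1/N$. The claim follows from \eqref{eq:smalldim}.
\end{proof}

\subsection{Character ratios of arbitrary representations: Proof of Theorem \ref{thm:char}}\label{sec:char}

Here $N\ge24$. Fix $g$, write $r=r(g)$, and let $h\sim\mu_g$. For smooth real functions on the conjugacy class of $g$ define
\[
 \partial_A\varphi(h)=\frac d{ds}\Big|_{s=0}\varphi(e^{-sA}he^{sA}),\qquad\cL=\sum_A\partial_A^2,\qquad\Gamma(\varphi,\psi)=\sum_A\partial_A\varphi\,\partial_A\psi.
\]
For such a function $V$, let $\E_V\varphi=\E[\varphi e^{-V}]/\E[e^{-V}]$. Invariance of $\mu_g$ gives $\E\,\partial_A(e^{-V}\partial_A\varphi)=0$, and therefore
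\begin{equation}\label{eq:ibp}
 \E_V\cL\varphi=\E_V\Gamma(\varphi,V).
\end{equation}

We apply this to the functions
\[
 y_k(h)=k-\|h_k\|^2,\qquad1\le k\le n,
\]
which measure how far $h$ moves the space $\mathcal V_k$. With $P=P_k$ and $Q=I-P$, orthogonality of $h$ gives
\begin{equation}\label{eq:y}
 y_k=\|QhP\|^2=\|PhQ\|^2=\|Qh^TP\|^2=\|Ph^TQ\|^2.
\end{equation}
We need two pointwise inequalities.

\begin{lemma}\label{lem:lap}
For $1\le k\le n$,
\[
 \cL y_k\ge2(N-6)k(1-r^2)-(2N+4k+8)y_k.
\]
\end{lemma}

\begin{lemma}\label{lem:grad}
For $1\le k\le l\le n$ we have $|\Gamma(y_k,y_l)|\le16y_k$.
\end{lemma}

It is essential that the second bound involves only the smaller index. We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:char}]
Suppose that $V$ is a linear combination of the functions $y_l$, $l\ge k$, with non-negative coefficients whose sum is at most $b$. By \eqref{eq:ibp} and the two lemmas,
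\[
 2(N-6)k(1-r^2)-(2N+4k+8)\E_Vy_k\le16b\,\E_Vy_k,
\]
that is,
\begin{equation}\label{eq:tilt}
 \E_Vy_k\ge\frac{(N-6)k(1-r^2)}{N+2k+4+8b}.
\end{equation}

Write $k_j=\lambda'_j$ and $w_j=w(u_j)$, and set
\[
 x_j=\frac{r^2+w_j}{1+w_j},\qquad\beta_j=\frac1{2x_j},\qquad b_j=\sum_{i\le j}\beta_i,\qquad V_j=\sum_{i\le j}\beta_iy_{k_i}.
\]
Apply the arithmetic-geometric mean inequality to the squared singular values of $h_{k_j}$, and then bound the logarithm by its tangent at $x_j$. This gives
\[
 \log|\det h_{k_j}|\le\frac{k_j}2\log\left(1-\frac{y_{k_j}}{k_j}\right)\le\frac{k_j}2\log x_j+\beta_j\left(k_j(1-x_j)-y_{k_j}\right).
\]
By Lemma \ref{lem:minors}, it is now enough to show that
\begin{equation}\label{eq:goal}
 \log\E e^{-V_j}-\log\E e^{-V_{j-1}}\le-\beta_jk_j(1-x_j),\qquad1\le j\le\lambda_1,
\end{equation}
where $V_0=0$.

Since $1/x_j\le1+1/w_j\le1+\frac14\sqrt{N/j}$, we have $8b_j\le4j+2\sqrt{Nj}$. Using $Nu_j\ge1$ and $N\le\frac43(N-6)$, we find
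\[
 N+2k_j+4+8b_j\le N-6+16Nu_j+2N\sqrt{u_j}\le(N-6)(1+w_j).
\]
The column heights are non-increasing, so \eqref{eq:tilt} applies to $V=V_{j-1}+sy_{k_j}$ for $0\le s\le\beta_j$, with $k=k_j$ and $b=b_j$. It yields
\[
 -\frac d{ds}\log\E e^{-V_{j-1}-sy_{k_j}}=\E_Vy_{k_j}\ge\frac{k_j(1-r^2)}{1+w_j}=k_j(1-x_j).
\]
Integration over $s$ proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lap}]
Let $P=P_k$ and $T=k-y_k=\tr(PhPh^T)$. Replacing $h$ by $e^{-sA}he^{sA}$ has the same effect on $T$ as replacing $P$ by $e^{sA}Pe^{-sA}$. Thus, with $S=hPh^T+h^TPh$,
\begin{equation}\label{eq:derivs}
 \partial_AT=\tr([A,P]S),\qquad\partial_A^2T=\tr([A,[A,P]]S)+2\tr\left([A,P]h[A,P]h^T\right).
\end{equation}
Put $\tau=\tr(Ph)$. From \eqref{eq:iso} and \eqref{eq:casimir},
\begin{align*}
 \sum_A[A,[A,P]]&=-2(N-1)P-2\bar P+2kI,\\
 \sum_A[A,P]h[A,P]&=-\bar Ph^T\bar P-Ph^TP+\tau(I-2P)+NrP.
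\end{align*}
We have $\tr(PS)=2T$, $\tr S=2k$ and $\tr(Ph^T)=\bar\tau$. Consequently
\[
 \tfrac14\cL y_k=(N-1)T+\tfrac12\tr(\bar PS)-k^2+\re\tr(h_k^2)-Nr\re\tau+|\tau|^2.
\]

Let $p=\re\tau/k$. Then $\tr(\bar PS)\ge0$, $|\tau|^2\ge k^2p^2$, and
\[
 T+\re\tr(h_k^2)=\tfrac12\|h_k+h_k^*\|^2\ge2kp^2.
\]
As $T\le k$, it follows that $(N-1)T+\re\tr(h_k^2)\ge NT-2k(1-p^2)$. Using also $2rp\le r^2+p^2$, we get
\begin{align}
 \frac{\cL y_k}{4k}&\ge\frac{NT}k-(k+2)(1-p^2)-Nrp\notag\\
 &\ge\frac N2(1-r^2)+\left(\frac N2-k-2\right)(1-p^2)-\frac{Ny_k}k.\label{eq:lap}
\end{align}

If $k\le\frac N2-2$, we use $p^2\le T/k$, that is, $1-p^2\ge y_k/k$. Then \eqref{eq:lap} is at least $\frac N2(1-r^2)-(\frac N2+k+2)y_k/k$, which suffices.

Suppose instead that $k>\frac N2-2$. The matrices $I\pm\frac12(h+h^T)$ are positive semidefinite, and $P+\bar P$ is a projection. Taking traces gives $2k(1\pm p)\le N(1\pm r)$, so
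\[
 1-p^2\le\left(\frac N{2k}\right)^2(1-r^2)\le\frac32(1-r^2).
\]
The coefficient of $1-p^2$ in \eqref{eq:lap} is at least $-2$. Hence \eqref{eq:lap} is at least $(\frac N2-3)(1-r^2)-Ny_k/k$. This suffices, because now $N\le\frac N2+k+2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:grad}]
Let $P,Q,S$ be as above, and let $P',Q',S'$ be the corresponding matrices for the index $l$. By \eqref{eq:derivs}, $\partial_Ay_k=-\tr(AB)$ and $\partial_Ay_l=-\tr(AB')$, where
\[
 B=[P,S]=PSQ-QSP,\qquad B'=[P',S']
\]
are skew-Hermitian. So $\Gamma(y_k,y_l)=\tr((B^T-B)B')$ by \eqref{eq:casimir}. Each of the two terms of $B$ has a factor $P$ at one end, and each of the two terms of $B^T$ has a factor $\bar P$ at one end. All four terms have norm $\|PSQ\|$. By Cauchy--Schwarz,
\[
 |\Gamma(y_k,y_l)|\le2\|PSQ\|\left(\|B'P\|+\|B'\bar P\|\right).
\]
We show that each of the three norms on the right is at most $2\sqrt{y_k}$, using \eqref{eq:y}. First,
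\[
 \|PSQ\|\le\|Ph^TQ\|+\|PhQ\|=2\sqrt{y_k}.
\]
Next, $P'P=P$ and $S'=2I-hQ'h^T-h^TQ'h$, so
\[
 B'P=-Q'S'P=Q'hQ'h^TP+Q'h^TQ'hP.
\]
Since $Q'\le Q$, this has norm at most $\|Qh^TP\|+\|QhP\|=2\sqrt{y_k}$. Finally, \eqref{eq:iso} gives $B'\bar P=P'S'\bar P$ and $\bar P'\le Q$. Taking complex conjugates in the second step,
\[
 \|B'\bar P\|\le\|P'h^T\bar P\|+\|P'h\bar P\|=\|\bar P'h^TP\|+\|\bar P'hP\|\le2\sqrt{y_k}.\qedhere
\]
\end{proof}

\subsection{Summing over large representations}

In Lemma \ref{lem:dim} of Appendix \ref{app} we prove
\begin{equation}\label{eq:dim}
 d_\lambda\le\prod_{j=1}^{\lambda_1}\left(1+\frac{30}{u_j}\right)^{\lambda'_j}.
\end{equation}
This has the same form as Theorem \ref{thm:char}, so the two can be compared column by column.

\begin{lemma}\label{lem:column}
If $D\le\sqrt N$, then $|a_\lambda|\le\prod_j\Theta(u_j)^{\lambda'_j}$, where
\[
 \Theta(u)=\begin{cases}\dfrac{62D}{Nu},&u\le N^{-1/8},\\[2ex]\left(1+\dfrac{30}u\right)^{-1},&u>N^{-1/8}.\end{cases}
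\]
\end{lemma}

\begin{proof}
Put $z=N^{-2\delta}$, which we may assume is at most $\frac14$, and let
\[
 \rho(u)=\frac{z+w(u)}{1+w(u)},\qquad\omega=\frac{\log(N/D)}{2\delta\log N}\in\left[\frac1{4\delta},\frac1{2\delta}\right].
\]
For $w>0$ the function $\ell\mapsto\log\frac{e^{-2\ell}+w}{1+w}$ is convex and vanishes at $0$. On $[0,\delta\log N]$ it lies below its chord, whence
\[
 \frac{r(g)^2+w(u)}{1+w(u)}\le\rho(u)^{\ell(g)/(\delta\log N)}.
\]
We have $\Lambda\ge\log(N/D)$ and $\rho\le1$. So Theorem \ref{thm:char} gives $\prod_i|r_\lambda(g_i)|\le\prod_j\rho(u_j)^{\omega\lambda'_j}$. By \eqref{eq:dim}, it remains to check that $(1+30/u)\rho(u)^\omega\le\Theta(u)$.

If $u\le N^{-1/8}$, then $w(u)\le26N^{-1/16}=o(z)$. Hence $\rho(u)^\omega\le2z^\omega=2D/N$, while $1+30/u\le31/u$.

Let $u>N^{-1/8}$ and $w=w(u)$. We must show that $\rho(u)^\omega\le(1+30/u)^{-2}$. If $z>w/(1+2w)$, then $w<2z$. In this case
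\[
 \rho(u)^\omega\le(3z)^{1/(4\delta)}\ll N^{-1/2},
\]
which is enough because $(1+30/u)^{-2}\gg N^{-1/4}$. If $z\le w/(1+2w)$, then $\rho(u)\le(1+\frac1{2w})^{-1}$. As $\omega\ge3600$, it suffices that
\[
 \left(1+\frac1{2w}\right)^{1800}\ge1+\frac{30}u.
\]
For $u\ge\frac14$ this follows from $w\le30u$ and the linear term of the binomial expansion. For $u\le\frac14$ it follows from $w\le15\sqrt u$ and the quadratic term.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $\lambda^\circ$ consist of the first $N$ columns of $\lambda$, and let $k=|\lambda^\circ|$. If $|\lambda|>K$ then $k>K$, because either $\lambda^\circ=\lambda$ or $k\ge N$.

The columns of $\lambda^\circ$ have $u_j\le1$. With $D_1=31\cdot62D=1922D$, they satisfy
\[
 \Theta(u_j)\le\frac1{31}\max\left(1,\frac{D_1}{Nu_j}\right).
\]
The maximum exceeds $1$ only when both $j$ and $\lambda'_j$ are less than $D_1$, and it is then at most $D_1/j$. Therefore
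\[
 \prod_{j\le N}\Theta(u_j)^{\lambda'_j}\le31^{-k}\prod_{j\le D_1}\left(\frac{D_1}j\right)^{D_1}\le31^{-k}e^{D_1^2}.
\]

A box in a column $j>N$ contributes the factor $j/(j+30N)$. A row of length $N+l$ thus contributes
\[
 c_l=\prod_{j=N+1}^{N+l}\frac j{j+30N}
\]
beyond $\lambda^\circ$. The identity $(l+31N)c_l-(l+1+31N)c_{l+1}=(30N-1)c_l$ telescopes to give
\[
 \sum_{l\ge0}c_l^2\le\sum_{l\ge0}c_l\le\frac{31N}{30N-1}\le2.
\]
As $\lambda^\circ$ has at most $k$ rows, summing over all its extensions costs a factor of at most $2^k$.

There are at most $2^k$ diagrams with $k$ boxes, and at most two representations for each diagram. Altogether,
\[
 \sum_{|\lambda|>K}|a_\lambda|^2\le2e^{2D_1^2}\sum_{k>K}\left(\frac4{961}\right)^k\le e^{2C_0D^2-K}.\qedhere
\]
\end{proof}

\section{Mixture of conjugacy classes}

We now let the classes be random. The resulting walk need not have a density, so we apply the $L^2$ estimates conditionally on the classes.

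\subsection{Random classes in total variation: Proof of Theorem \ref{thm:general}}

Let $U_1,\dots,U_t$ be Haar distributed, independent of one another and of the $g_i$. The product $X=\prod_iU_i^{-1}g_iU_i$ has the same law as $g_1\cdots g_t$. Conditionally on the $g_i$ its law is $\mu_{g_1}*\dots*\mu_{g_t}$, and the parameters $m$ and $m_*$ of Section \ref{sec:det} equal $M$ and $M_*$. Partition the probability space into the events
\[
 \mathscr E_1=\{M_*\le D_0\},\qquad\mathscr E_2=\{M_*=|M|>D_0\},\qquad\mathscr E_3=\{M_*>\max(|M|,D_0)\}.
\]
Since $D_0\ge1$, the probability of $\mathscr E_3$ is at most the probability in the theorem. Define sub-probability measures on $SO(N)$ and on $\R$ by
\[
 \alpha_i=\PP(X\in\cdot\,,\ \mathscr E_i),\qquad\tilde\alpha_i=\PP(M+Z\in\cdot\,,\ \mathscr E_i).
\]
For measures $\alpha$ on $SO(N)$ and $\tilde\alpha$ on $\R$, put
\[
 \Delta(\alpha)=\sup_B(\nu(B)-\alpha(B)),\qquad\tilde\Delta(\tilde\alpha)=\sup_B(\gamma(B)-\tilde\alpha(B)).
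\]
The two distances in the theorem are $\Delta(\alpha_1+\alpha_2+\alpha_3)$ and $\tilde\Delta(\tilde\alpha_1+\tilde\alpha_2+\tilde\alpha_3)$.

Removing the third measure increases each of these by an amount in $[0,\PP(\mathscr E_3)]$. Their difference therefore changes by at most $\PP(\mathscr E_3)$.

To remove the second measure, let $G=\{|\tr|<D_0/2\}$. Replacing $B$ by $B\cap G$ in the supremum shows that
\[
 0\le\Delta(\alpha_1)-\Delta(\alpha_1+\alpha_2)\le\alpha_2(G)+\nu(G^c).
\]
This is $O(N^{-\kappa})$ by Lemmas \ref{lem:far} and \ref{lem:clt} and the Gaussian tail bound. The same argument with the interval $(-D_0/2,D_0/2)$ gives
\[
 0\le\tilde\Delta(\tilde\alpha_1)-\tilde\Delta(\tilde\alpha_1+\tilde\alpha_2)\le2\PP(|Z|\ge D_0/2)\ll N^{-\kappa}.
\]

It remains to compare $\Delta(\alpha_1)$ with $\tilde\Delta(\tilde\alpha_1)$. Let $H(x)=\E[\one_{\mathscr E_1}H_M(x)]$. On $\mathscr E_1$ we have $|M|\le D\le D_0$. By Proposition \ref{prop:density} and Minkowski's inequality, $\alpha_1$ has a density within $O(N^{-1/4})$ of $H(\tr)$ in $L^2(\nu)$. By \eqref{eq:Htail}, the density of $\tilde\alpha_1$ with respect to $\gamma$ is within $O(N^{-1/4})$ of $H$ in $L^2(\gamma)$. With $\varphi=\max(1-H,0)$, it follows that
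\[
 \Delta(\alpha_1)=\int\varphi(\tr)\,d\nu+O(N^{-1/4}),\qquad\tilde\Delta(\tilde\alpha_1)=\int\varphi\,d\gamma+O(N^{-1/4}).
\]
Let $\gamma_N$ be the law of the trace under $\nu$. By \eqref{eq:Hnorm}, the norms of $\varphi$ in $L^2(\gamma_N)$ and in $L^2(\gamma)$ are $O(e^{D_0^2/2})=O(N^{1/4})$. Cauchy--Schwarz and Lemma \ref{lem:clt} now give
\[
 \left|\int\varphi\,d(\gamma_N-\gamma)\right|\le\left(\int\varphi^2\,d(\gamma_N+\gamma)\right)^{1/2}\left(2\|\gamma_N-\gamma\|_\TV\right)^{1/2}\ll N^{-1/4}.
\]
This proves Theorem \ref{thm:general}. \qed

\begin{proof}[Deduction of the total variation statement in Theorem \ref{thm:class}]
For steps of law $\mu_g$, the variable $M=Nr(g)^t$ is constant. Either $M_*=|M|$ or $M_*=N^{1-\delta t}\le1$. So the probability in Theorem \ref{thm:general} is zero.
\end{proof}

\subsection{Random rotations: Proof of Theorem \ref{thm:kac} and Corollary \ref{cor:rank}}

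When $M$ is concentrated, it can be replaced by its mean.

\begin{lemma}\label{lem:conc}
Let $g$ have a conjugation invariant law $\mu$, with $\bar r=\E r(g)\ne0$, and let $v=\Var(r(g))/\bar r^2$. Then
\[
 \|\mu^{*t}-\nu\|_\TV=\Psi(N\bar r^{\,t})+O\left(N^{-\kappa}+(tv)^{1/4}+t\,\PP\left(|r(g)|<N^{-\delta}\right)\right).
\]
\end{lemma}

\begin{proof}
The probability in Theorem \ref{thm:general} is at most $t\,\PP(|r(g)|<N^{-\delta})$. We may assume $0<tv\le1$, since otherwise $M$ is constant or there is nothing to prove. The mean of $M$ is $\bar m=N\bar r^{\,t}$, and its variance is $\epsilon^2\bar m^2$, where $\epsilon^2=(1+v)^t-1\le2tv$.

If $|\bar m|\le\epsilon^{-1/2}$, then
\[
 \|\law(M+Z)-\law(\bar m+Z)\|_\TV\le\E|M-\bar m|\le\sqrt\epsilon.
\]
If $|\bar m|>\epsilon^{-1/2}$, apply Chebyshev's inequality with the test set $\{|x|<|\bar m|/2\}$. It shows that both $\|\law(M+Z)-\gamma\|_\TV$ and $\Psi(\bar m)$ are $1-O(\epsilon)$. In either case the lemma follows from Theorem \ref{thm:general}.
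\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
On the support of $\mu$ we have $0\le1-r\le2k/N\le\frac12$. Hence $r\ge N^{-\delta}$ and
\[
 v\le4\,\E(1-r)^2\le\frac{8k}N(1-\bar r).
\]
If $t(1-\bar r)\le2\log N$, then $tv\ll k\log N/N$ and Lemma \ref{lem:conc} applies. Otherwise $\E|M|=N\bar r^{\,t}\le1/N$. Both $\Psi(N\bar r^{\,t})$ and $\|\law(M+Z)-\gamma\|_\TV$ are then at most $1/N$, and Theorem \ref{thm:general} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kac}]
Since $\tr R_\theta=N-4\sin^2\frac\theta2$, the first statement is the case $k=2$ of Corollary \ref{cor:rank}, as we may take $\kappa\le\frac15$. At the time given in the second statement,
\[
 N\left(1-\frac{4\xi(\sigma^2)}N\right)^t=e^{-c}\left(1+O_c\left(\frac{\log N}N\right)\right),
\]
uniformly in $\xi$.
\end{proof}

\section{Brownian motion}

We prove Corollary \ref{cor:BM}. Fix $N$ and $s$. For every integer $t\ge1$, the law of $B_s$ is the $t$-fold convolution of the law of $B_{s/t}$. The latter is conjugation invariant and has $\bar r=e^{-s/(2t)}$.

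The function $(1-r)^2$ vanishes to fourth order at the identity, so its Laplacian vanishes there too. Taylor expansion of the heat semigroup gives
\[
 \E\left(1-r(B_{s/t})\right)^2=O_{N,s}(t^{-2}).
\]
It follows that both $tv$ and $t\,\PP(|r(B_{s/t})|<N^{-\delta})$ tend to $0$ as $t\to\infty$. The implied constant in Lemma \ref{lem:conc} is absolute and $N\bar r^{\,t}=Ne^{-s/2}$, so letting $t\to\infty$ proves the corollary. \qed

\section{Open problems}

We close with some questions that our estimates do not settle.
\begin{itemize}
\item Does Theorem \ref{thm:class} hold for all $t\ge3$? It fails for $t=2$. If $N$ is even and $g^2=-I$, then $m=0$, but every eigenvalue of a product of two conjugates of $g$ has even multiplicity, so $\mu_g^{*2}$ is singular.
\item What is the true order of the error in Theorem \ref{thm:kac}? Our value of $\kappa$ is very small.
\item Lemma \ref{lem:minors} has an analogue on every compact connected Lie group. It would be interesting to carry out the argument of Section \ref{sec:char} on the unitary and symplectic groups, and for spherical functions on symmetric spaces.
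\item For random angles, the $L^2$ cut-off can occur later than the total variation cut-off \cite[Theorem 1.3]{HJ}. What is the $L^2$ profile in that case?
\end{itemize}

\appendix

\section{Bounds for dimensions}\label{app}

Here we prove \eqref{eq:dim} by cutting the diagram along its diagonal. A comparison of the dimension with diagonal hooks also appears in \cite[Section 3]{AGKL}.

\begin{lemma}\label{lem:dim}
For every irreducible representation of $SO(N)$, with $u_j$ as in \eqref{eq:uw},
\[
 d_\lambda\le\prod_{j=1}^{\lambda_1}\left(1+\frac{30}{u_j}\right)^{\lambda'_j}.
\]
\end{lemma}

\begin{proof}
The representation occurs in the restriction of the irreducible $GL_N$-module with diagram $\lambda$. By the hook content formula \cite[Lecture 6]{FH},
\[
 d_\lambda\le\prod_{(i,j)\in\lambda}\frac{N+j-i}{\mathrm{hook}(i,j)}.
\]

Consider the boxes of row $i$ with $j\ge i$, and suppose that their number $a=\lambda_i-i+1$ is positive. Since $\mathrm{hook}(i,j)\ge\lambda_i-j+1$, they contribute at most $\binom{N+a}a$. The ratio of this quantity to $\prod_{j=i}^{\lambda_i}(1+N/j)$ can be written in two ways:
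\[
 \prod_{q=1}^a\frac{(N+q)(q+i-1)}{q(N+q+i-1)}=\frac{\binom{N+a}a\binom{N+i-1}{i-1}}{\binom{N+\lambda_i}{\lambda_i}}.
\]
The left side is at most $\binom{\lambda_i}a\le2^{\lambda_i}$. The right side is at most $\binom{N+i-1}{i-1}\le2^{2N}$. So the ratio is at most $2^{\min(\lambda_i,2N)}$.

Consider next the boxes of column $j$ with $i>j$, and suppose that their number $b=\lambda'_j-j$ is positive, so that $j\le n$. Since $\mathrm{hook}(i,j)\ge\lambda'_j-i+1$, they contribute at most
\[
 \frac{N^b}{b!}=\binom{\lambda'_j}b\prod_{i=j+1}^{\lambda'_j}\frac Ni\le2^{\lambda'_j}\prod_{i=j+1}^{\lambda'_j}\frac Ni.
\]

The powers of $2$ amount to a factor of at most $4$ for each box in the first $2N$ columns. As $4(1+N/x)\le1+10N/x$ for $0<x\le2N$, we obtain
\[
 d_\lambda\le\prod_{(i,j)\in\lambda}\left(1+\frac{10N}{\max(i,j)}\right).
\]
Let column $j$ have height $k$. If $k\le j$, it contributes $(1+10/u_j)^k$. If $k>j$, it contributes at most $(11N)^k/k!\le(11eN/k)^k\le(30/u_j)^k$.
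\end{proof}

\end{document}
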